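\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\grad}{grad}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Sol}{\mathcal{S}}

\begin{document}
\title[Periodic orbits on almost every energy level]{Periodic orbits on almost every energy level of an exact symplectic 4-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that every smooth proper Hamiltonian on an exact symplectic 4-manifold has a periodic orbit on almost every nonempty energy level.
The proof uses the Seiberg--Witten equations on the levels themselves, and needs no bound on the Hofer--Zehnder capacity.
\end{abstract}
\maketitle
\tableofcontents

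\section{Introduction}
\begin{quote}
``This indicates that finiteness is a strong statement and is usually difficult to prove.''
Johanna Bimmermann \cite{Problems}, on the Hofer--Zehnder capacity.
\end{quote}
A compact regular energy level of a Hamiltonian system need not carry a periodic orbit.
In \(\mathbb{R}^{2n}\), Hofer and Zehnder \cite{HZ87} proved that a dense set of nearby levels do, and Struwe \cite{Struwe} proved that almost all nearby levels do.
The \emph{almost existence problem} asks which symplectic manifolds share this property.
Not all do: Zehnder \cite{Zehnder} found a symplectic 4-torus with an interval of levels free of periodic orbits.
The symplectic form is not exact on those levels.

The usual way to prove almost existence is to show that the Hofer--Zehnder capacity is finite \cite[chapter 4]{HZ94}.
For cotangent bundles, this has been done under various topological hypotheses by Irie \cite{Irie}, by Albers, Frauenfelder and Oancea \cite{AFO}, and by Frauenfelder and Pajitnov \cite{FP}.
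Hofer and Viterbo \cite{HV} treated hypersurfaces which enclose the zero section.
For the disk cotangent bundle of a closed orientable surface of genus at least two, finiteness of the capacity is an open question \cite{Problems}.
As far as I know, even the existence of periodic orbits on a dense set of levels was open for a general proper Hamiltonian on the cotangent bundle of such a surface.

In dimension four there are other tools.
Taubes \cite{Taubes} used the Seiberg--Witten equations to find a periodic orbit on every level of contact type, and Hutchings and Taubes \cite{HT} treated stable Hamiltonian levels other than torus bundles over the circle.
On an arbitrary exact level of nonzero helicity, Taubes \cite{TaubesErgodic} showed that the flow is not uniquely ergodic, but his argument need not produce a periodic orbit.
Prasad \cite{Prasad} used holomorphic curves to find two periodic orbits on almost every compact regular level in \(\mathbb{R}^4\).

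This paper solves the almost existence problem for exact levels in dimension four.
Take a compact regular level of a smooth Hamiltonian on any symplectic 4-manifold, and suppose only that the symplectic form restricts to an exact form on it.
Then almost every nearby level carries a periodic orbit (theorem~\ref{thm:main}).
There is no convexity, stability or displaceability hypothesis, and the ambient manifold plays no role.
In particular, almost existence holds in every exact symplectic 4-manifold, and so in the cotangent bundle of every surface.
I do not prove that the capacity is finite.

The equations, the form of their a priori estimates, and the plan of differentiating a min-max value are all due to Taubes \cite{Taubes,TaubesErgodic}.
Differentiating a monotone min-max value in the energy is Struwe's trick \cite{Struwe}.
The new step is to vary the energy and Taubes's large parameter together.
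The min-max value then satisfies a transport inequality with integrable speed, and this takes the place of the contact condition.

\section{Overview}

Section~\ref{sec:families} restates the problem in terms of a family of 1-forms \(\eta_a\) on a 3-manifold, where \(a\) is the energy.
Section~\ref{sec:monopoles} writes down the Seiberg--Witten equations perturbed by \(r\,d\eta_a\), and estimates their solutions in terms of one number \(N\), which measures the total length of the vortex lines.
We will look for solutions with \(r\to\infty\) and \(N\) bounded.

Section~\ref{sec:values} uses monopole Floer homology to pick out a critical value for each pair \((r,a)\), and calculates its derivatives.
Section~\ref{sec:transport} is the heart of the proof.
After normalization, the derivative of the critical value in \(a\) is at least a fixed multiple of \(N\), while its derivative in \(r\) is at most a fixed multiple of \(Nr^{-129/128}\).
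So the normalized value stays bounded as \(r\to\infty\), and \(N\) stays bounded along a sequence for almost every \(a\).

Section~\ref{sec:limit} shows that such a sequence either detects a periodic orbit or has small \(N\).
Section~\ref{sec:main} rules out the second possibility for almost every \(a\), and draws some consequences.

\section{Families of energy levels}\label{sec:families}

Let \(H\) be a smooth function on a symplectic 4-manifold \((X,\Omega)\), and let \(I\) be a compact interval of regular values with \(H^{-1}(I)\) compact.
Each component of \(H^{-1}(I)\) is a product \(Y\times I\), on which \(H\) is the second coordinate \(a\).
If \(\Omega\) is exact on one slice, then it is exact on \(Y\times I\).
Subtracting an exact form from a primitive, we can remove its \(da\) term.
The primitive is then a family of 1-forms \(\eta_a\) on \(Y\), and
\[
\Omega=\omega_a+da\wedge\dot\eta_a,\qquad \omega_a=d\eta_a,\qquad \dot\eta_a=\partial_a\eta_a .
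\]
Nondegeneracy of \(\Omega\) says that \(\dot\eta_a\wedge\omega_a\) vanishes nowhere.
Periodic orbits of energy \(a\) are the closed leaves of the line field \(\ker\omega_a\).

Accordingly, an \emph{exact family} is a smooth family of 1-forms \(\eta_a\), \(a\in I\), on a closed connected oriented 3-manifold \(Y\), with \(\dot\eta_a\wedge d\eta_a>0\).
Call \(a\) \emph{aperiodic} if \(\ker\omega_a\) has no closed leaf.
The \emph{helicity}
\[
h(a)=\int_Y\eta_a\wedge\omega_a
\]
has derivative \(2\int\dot\eta_a\wedge\omega_a>0\), so it vanishes at most once.
To prove that the aperiodic values form a null set, it is therefore enough to treat intervals on which \(h\neq0\).

Until section~\ref{sec:main}, fix an exact family with \(h\neq 0\) on \(I\), and a Riemannian metric \(g\) on \(Y\).
Unless we say otherwise, \(C\) denotes a positive constant which depends only on these data and may change from line to line.
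Norms without subscripts are \(L^2\) norms.

\section{The monopole equations}\label{sec:monopoles}

\subsection{The functional}

Choose a spin structure on \(Y\), with complex spinor bundle \(S\) and spin connection \(\nabla_0\).
Normalize Clifford multiplication by \(\rho(e_1)\rho(e_2)\rho(e_3)=1\) for an oriented orthonormal frame.
A real 1-form \(b\) gives a connection \(\nabla_b=\nabla_0-ib\) and a Dirac operator \(D_b\), with Weitzenb\"ock formula
\begin{equation}\label{eq:W}
D_b^2=\nabla_b^*\nabla_b+\tfrac14\scal+i\rho(*db).
\end{equation}
For a spinor \(\Psi\), define a real 1-form \(q(\Psi)\) by \(\langle q(\Psi),\zeta\rangle=-i\langle\rho(\zeta)\Psi,\Psi\rangle\).
Then \(|q(\Psi)|=|\Psi|^2\) and \(\rho(q(\Psi))\Psi=i|\Psi|^2\Psi\).

For each real 1-form \(\theta\), the perturbed Chern--Simons--Dirac functional is
\[
L_\theta(b,\Psi)=\tfrac12\cs(b)-\int\theta\wedge db+\tfrac12\int\langle D_b\Psi,\Psi\rangle,
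\qquad
\cs(b)=\int b\wedge db .
\]
Both \(L_\theta\) and \(\cs\) are invariant under all gauge transformations.
The critical points of \(L_\theta\) solve
\begin{equation}\label{eq:SW}
*db=*d\theta-\tfrac12q(\Psi),\qquad D_b\Psi=0 .
\end{equation}
A \emph{solution at \((r,a)\)} is a critical point for \(\theta=r\eta_a\), where \(r\ge2\) and \(a\in I\).
Its critical value is
\begin{equation}\label{eq:value}
L_{r\eta_a}(b,\Psi)=\tfrac12\cs(b)-r\int\eta_a\wedge db .
\end{equation}
A \emph{reducible} solution, meaning one with \(\Psi=0\), has \(db=r\omega_a\) and so \(\cs(b)=r^2h(a)\).

\subsection{Rescaling the metric}\label{subsec:rescale}

The functional is unchanged if we replace \(g\) by \(e^{2\varphi}g\) and \(\Psi\) by \(e^{-\varphi}\Psi\).
So we can do Floer theory in the fixed metric \(g\), but estimate solutions at \((r,a)\) in the metric \(g_a=|\omega_a|_g\,g\), in which \(\omega_a\) has length one.
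These metrics form a compact smooth family.
We use \(g_a\) for the rest of this section and in section~\ref{sec:limit}.

Let \(\lambda=*\omega_a\), and let \(v\) be the dual unit vector field, which spans \(\ker\omega_a\).
Split \(S=E\oplus E'\) into the eigenbundles of \(\rho(\lambda)\) with eigenvalues \(i\) and \(-i\).
Write the rescaled spinor as \(\sqrt{2r}\,\psi\), with \(\psi=(\alpha,\beta)\).
The equations become \(*db=r(\lambda-q(\psi))\) and \(D_b\psi=0\).
The \(\lambda\) component of \(q(\psi)\) is \(|\alpha|^2-|\beta|^2\), and the orthogonal part has length \(2|\alpha||\beta|\), so
\begin{equation}\label{eq:curv}
*db=r(1-|\psi|^2)\lambda+e,\qquad |e|\le Cr|\psi||\beta| .
\end{equation}
Write \(\nabla\) for the connections that \(\nabla_b\) induces on \(E\) and \(E'\).
Then
\[
\nabla_b\psi=(\nabla\alpha+T\beta,\ \nabla\beta+T'\alpha),
\]
where the tensors \(T,T'\) do not depend on \(b\).
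The curvature \(F\) of \(E\) satisfies \(iF=db+f_a\), where the smooth 2-form \(f_a\) does not depend on \(b\).
Finally, let
\[
N=1+r\int\bigl|1-|\psi|^2\bigr| .
\]

\subsection{Estimates}

The following estimates are versions of those in \cite{Taubes,TaubesErgodic}.
We prove them, since we need them uniformly in \(a\).

\begin{lemma}\label{lem:basic}
Every solution at \((r,a)\) satisfies
\begin{gather*}
|\psi|^2\le1+C/r,\qquad |db|\le Cr,\qquad |\nabla db|\le Cr^{3/2},\\
\|\nabla\alpha\|^2+r\|\nabla\beta\|^2+r^2\|\beta\|^2+\|e\|^2\le CN .
\end{gather*}
\end{lemma}
\begin{proof}
Equation~\eqref{eq:W} gives
\begin{equation}\label{eq:second}
\nabla_b^*\nabla_b\psi+r\bigl((|\psi|^2-1)\alpha,\ (|\psi|^2+1)\beta\bigr)+\tfrac14\scal\,\psi=0 .
\end{equation}
Pairing with \(\psi\) at a maximum of \(|\psi|\) gives \(r|\psi|^4\le(r+C)|\psi|^2\).
This proves the first two estimates.

Rescale a ball of radius \(r^{-1/2}\) to unit size.
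The curvature and \(\psi\) are then bounded.
In a Coulomb gauge, the connection is bounded in \(W^{1,p}\) on a smaller ball, for each finite \(p\).
The Dirac equation now bounds \(\psi\) in \(W^{2,p}\), hence in \(C^1\), on a still smaller ball.
Scaling back, \(|\nabla_b\psi|\le Cr^{1/2}\).
Differentiating \(*db=r(\lambda-q(\psi))\) gives the third estimate.

Pair \eqref{eq:second} with \(\psi\) and integrate:
\[
\|\nabla_b\psi\|^2\le r\int|\psi|^2(1-|\psi|^2)+C\le CN .
\]
Hence \(\|\nabla\alpha\|^2\le CN\).
Next pair \eqref{eq:second} with \((0,\beta)\) and integrate.
After an integration by parts in the term \(\int\langle T'\alpha,\nabla\beta\rangle\), we find
\[
\|\nabla\beta\|^2+r\|\beta\|^2\le C\bigl(\|\nabla\alpha\|+1\bigr)\|\beta\|\le CN^{1/2}\|\beta\| .
\]
So \(r\|\beta\|\le CN^{1/2}\) and \(\|\nabla\beta\|^2\le CN/r\).
The bound on \(e\) follows from \eqref{eq:curv}.
\end{proof}

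\begin{lemma}\label{lem:N}
There is a constant \(C_1\) so that every solution at \((r,a)\) satisfies
\[
\int\dot\eta_a\wedge db+C_1\ge\frac{N}{C_1},\qquad
\|db\|_{L^1}\le CN,\qquad
|\cs(b)|\le Cr^{2/3}N^{4/3}.
\]
\end{lemma}
\begin{proof}
The function \(p=\langle\dot\eta_a,\lambda\rangle=*(\dot\eta_a\wedge\omega_a)\) is positive.
By \eqref{eq:curv},
\[
\int\dot\eta_a\wedge db=r\int p\,(1-|\psi|^2)+\int\langle\dot\eta_a,e\rangle .
\]
Since \(r(1-|\psi|^2)\ge-C\), the first term is at least \(N/C-C\).
The second is at most \(CN^{1/2}\) in absolute value.
This proves the first estimate, and the second is immediate from \eqref{eq:curv}.

Let \(b'\) be the coexact part of \(b\), so that \(\cs(b)=\int b'\wedge db\).
The Green's function representation gives, for every \(t>0\),
\[
|b'(x)|\le C\int\frac{|db|}{\operatorname{dist}(x,\cdot)^2}\le C\bigl(rt+Nt^{-2}\bigr).
\]
Take \(t=(N/r)^{1/3}\), and multiply by \(\|db\|_{L^1}\).
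\end{proof}

\section{Critical values}\label{sec:values}

\subsection{Monopole Floer homology}

We use the following facts from Kronheimer and Mrowka \cite{KM}.
They apply because our \(\operatorname{spin}^c\) structure has vanishing first Chern class, and because the term in \(\theta\) is a tame perturbation.
The same perturbations are used in \cite{Taubes}.

There is a Banach space of gauge invariant perturbations \(\pp\) of the functional \cite[section 11]{KM}.
Its norm can be chosen so that
\[
|\pp(b,\Psi)|\le\|\pp\|,\qquad \|\grad\pp(b,\Psi)\|\le\|\pp\|(1+\|\Psi\|).
\]
For each \(\theta\) and generic \(\pp\), there are two \(\mathbb{Z}\)-graded complexes \(\check C\) and \(\hat C\), with finitely many generators in each degree \cite[sections 14 and 22]{KM}.
\begin{enumerate}
\item
Each gauge orbit of irreducible critical points of \(L_\theta+\pp\) is a generator of both complexes.
Up to a fixed constant, its degree is minus the spectral flow from a fixed reference operator to its extended Hessian.
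\item
Each gauge orbit of reducible critical points contributes one generator to \(\check C\) for each positive eigenvalue of the perturbed Dirac operator, and one to \(\hat C\) for each negative eigenvalue.
Up to a bounded error, their degrees start at the number given by the same spectral flow, and rise in steps of two in \(\check C\), or fall in steps of two in \(\hat C\).
\item
The differentials count broken downward gradient trajectories.
A generic path between two choices of \((\theta,\pp)\) gives continuation maps, which count broken trajectories of the time dependent gradient flow.
These maps preserve degree and induce isomorphisms on homology \cite[sections 23--26]{KM}.
\item
The homology of \(\check C\) is nonzero in infinitely many positive degrees, and that of \(\hat C\) is nonzero in infinitely many negative degrees \cite[corollary 35.1.3]{KM}.
\item
If \(\theta_j\to\theta\) smoothly and \(\pp_j\to0\), then any sequence of critical points of \(L_{\theta_j}+\pp_j\) has a subsequence converging, modulo gauge, to a critical point of \(L_\theta\).
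\end{enumerate}

Choose one of the two complexes, and a degree \(k\) in which its homology is nonzero.
Give each chain the largest value that \(L_\theta+\pp\) takes on its generators.
Let \(\Lambda(\theta,\pp)\) be the least value of a cycle of degree \(k\) which is not a boundary.

\begin{lemma}\label{lem:Lip}
The limit \(\Lambda(\theta)=\lim_{\pp\to0}\Lambda(\theta,\pp)\) exists.
It is a Lipschitz function of \(\theta\), in the \(L^2\) norm, on each \(C^1\)-bounded set of smooth 1-forms.
\end{lemma}
\begin{proof}
In this proof, constants also depend on the bounded set, which we take to be convex.
By \eqref{eq:W},
\[
\bigl\|{*db}+\tfrac12q(\Psi)\bigr\|^2+\|D_b\Psi\|^2
=\|db\|^2+\|\nabla_b\Psi\|^2+\tfrac14\int\bigl(|\Psi|^4+\scal|\Psi|^2\bigr).
\]
Hence \(\|db\|+\|\Psi\|^2\le C(1+\|\grad L_0\|)\).
For \(\|\pp\|\le1\), it follows that
\[
\|db\|\le C(1+G),\qquad G=\|\grad(L_\theta+\pp)\| .
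\]
Take two choices \((\theta_0,\pp_0)\) and \((\theta_1,\pp_1)\) with small \(\pp_0,\pp_1\), and let
\[
\delta=\|\theta_1-\theta_0\|+\|\pp_0\|+\|\pp_1\| .
\]
We can assume that \(\delta>0\).
Join them by a generic path \((\theta_\tau,\pp_\tau)\), constant outside \(0\le\tau\le1\), with \(\|\partial_\tau\theta_\tau\|+\|\partial_\tau\pp_\tau\|\le C\delta\).
Along any trajectory of the time dependent gradient flow,
\[
\frac{d}{d\tau}\bigl(L_{\theta_\tau}+\pp_\tau\bigr)\le-G^2+C\delta(1+G)\le C\delta
\]
for \(0\le\tau\le1\), and this derivative is nonpositive at all other times.
So the continuation map raises the value of a chain by at most \(C\delta\).
It induces an isomorphism on homology, so \(\Lambda(\theta_1,\pp_1)\le\Lambda(\theta_0,\pp_0)+C\delta\).
Exchanging the two choices proves both claims.
\end{proof}

\subsection{Degree and the Chern--Simons invariant}

We use Taubes's asymptotic formula for spectral flow \cite[section 5]{Taubes}, \cite{TaubesFlow}, which concerns Dirac operators on any closed Riemannian 3-manifold.
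There is a universal constant \(\kappa\neq0\) with the following property.
If \(r\ge2\), \(|db|\le Kr\) and \(|\nabla db|\le Kr^{3/2}\), then the real spectral flow from \(D_0\) to \(D_b\) differs from \(-\kappa\cs(b)\) by at most \(C_Kr^{31/16}\).
Here \(C_K\) depends only on \(K\) and on the Riemannian spin manifold.
(In fact \(|\kappa|=1/4\pi^2\); we will not need its sign.)

\begin{lemma}\label{lem:degree}
Let \((b,\Psi)\) be a solution at \((r,a)\).
Suppose that it is a limit of critical points of \(L_{r\eta_a}+\pp_j\), with \(\pp_j\to0\), each underlying a generator of degree \(k\).
\begin{enumerate}
\item If these generators are irreducible, then \(|k-\kappa\cs(b)|\le Cr^{31/16}\).
\item If they are reducible generators of \(\check C\), then \(k\ge\kappa r^2h(a)-Cr^{31/16}\).
\item If they are reducible generators of \(\hat C\), then \(k\le\kappa r^2h(a)+Cr^{31/16}\).
\end{enumerate}
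The constant does not depend on \(k\).
\end{lemma}
\begin{proof}
The extended Hessian at \((b,\Psi)\) is the sum of an operator \(P\oplus D_b\) and a bundle endomorphism of norm at most \(C|\Psi|\le Cr^{1/2}\).
Here \(P\) is a fixed first order elliptic self-adjoint operator on pairs consisting of a 1-form and a function.

By \eqref{eq:W}, \(D_b^2\ge\nabla_b^*\nabla_b-Cr\).
By Kato's inequality, the trace of \(\exp(-\nabla_b^*\nabla_b/r)\) is at most twice the trace of the scalar heat operator at time \(1/r\), so at most \(Cr^{3/2}\).
Therefore \(P\oplus D_b\) has \(O(r^{3/2})\) eigenvalues in any fixed multiple of the interval \([-r^{1/2},r^{1/2}]\).
Switching on the endomorphism, and then moving to the nearby perturbed Hessian for large \(j\), thus contributes at most \(Cr^{3/2}\) to the spectral flow.

The remaining spectral flow is that of \(D_b\).
Lemma~\ref{lem:basic} lets us apply Taubes's formula to it, in the fixed metric \(g\).
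Facts (1) and (2) give the result, since \(\cs(b)=r^2h(a)\) when the limit is reducible.
\end{proof}

If \(\kappa h>0\) on \(I\), work with \(\check C\) and positive \(k\).
If \(\kappa h<0\), work with \(\hat C\) and negative \(k\).
By fact (4), we can take \(|k|\) as large as we like.
Define
\[
R=|k|^{32/63},\qquad \Lambda(r,a)=\Lambda(r\eta_a)\quad\text{for } r\ge R,\ a\in I .
\]
From now on \(R\) is large, and no constant \(C\) depends on \(R\).
Let \(\Sol(r,a)\) be the set of solutions at \((r,a)\) whose critical value is \(\Lambda(r,a)\) and which satisfy the inequality in lemma~\ref{lem:degree}(1).

\begin{lemma}\label{lem:S}
For all \(r\ge R\) and \(a\in I\), the set \(\Sol(r,a)\) is not empty, and its elements satisfy
\[
\frac{|\cs(b)|}{r^2}\le CNr^{-129/128}.
\]
The elements of \(\Sol(R,a)\) also satisfy \(N\ge R^{125/128}/C\).
\end{lemma}
\begin{proof}
Take generic \(\pp_j\to0\), and generators of degree \(k\) at which \(\Lambda(r\eta_a,\pp_j)\) is attained.
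A subsequence converges to a solution with critical value \(\Lambda(r,a)\).
Since \(|k|=R^{63/32}\le r^{63/32}\), and \(|h|\) is bounded below on \(I\), our choice of complex makes cases (2) and (3) of lemma~\ref{lem:degree} impossible for large \(R\).
So the limit lies in \(\Sol(r,a)\).

Every element of \(\Sol(r,a)\) has \(|\cs(b)|\le Cr^{63/32}\).
Combine this with lemma~\ref{lem:N}:
\[
|\cs(b)|=|\cs(b)|^{3/4}|\cs(b)|^{1/4}\le C\,r^{1/2}N\,r^{63/128}.
\]
At \(r=R\), we also have \(|\cs(b)|\ge R^{63/32}/C\), because \(63/32>31/16\).
Lemma~\ref{lem:N} then gives \(N^{4/3}\ge R^{125/96}/C\).
\end{proof}

\subsection{Differentiating the critical value}

\begin{lemma}\label{lem:derivative}
Take a smooth path \((r(t),a(t))\) in \([R,\infty)\times I\), and let \(\theta(t)=r(t)\eta_{a(t)}\).
Wherever \(\Lambda(\theta(t))\) is differentiable, there is an element \((b,\Psi)\) of \(\Sol(r(t),a(t))\) with
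\[
\frac{d}{dt}\Lambda(\theta(t))=-\int\theta'(t)\wedge db .
\]
\end{lemma}
\begin{proof}
Take \(t_j\to t\), with \(t_j\neq t\), and \(x_j=(b_j,\Psi_j)\in\Sol(r(t_j),a(t_j))\).
After passing to a subsequence and changing gauge, \(d^*b_j=0\) and \(x_j\) converges to some \(x=(b,\Psi)\).
The conditions defining \(\Sol\) are closed, so \(x\in\Sol(r(t),a(t))\).

Let \(Z\) be the Hilbert space of \(H^{1/2}\) pairs whose 1-form is coclosed.
Since \(H^{1/2}\subset L^3\), the functional \(L=L_{\theta(t)}\) is a continuous cubic polynomial on \(Z\).
Its Hessian at \(x\), as a map \(Z\to Z^*\), is a compact perturbation of \(*d\oplus D_0\), so it is Fredholm of index zero.
For an analytic function with such a Hessian, the {\L}ojasiewicz--Simon inequality \cite{Simon,FM} gives constants \(\vartheta\in(0,1)\) and \(K\) with
\[
|L(y)-L(x)|^{\vartheta}\le K\|dL(y)\|_{Z^*}
\]
for \(y\) near \(x\).
Since \(x_j\) is critical for \(L_{\theta(t_j)}\), we have \(dL(x_j)=O(|t_j-t|)\).
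Hence \(L(x_j)-L(x)=o(|t_j-t|)\).
Now divide the identity
\[
\Lambda(\theta(t_j))-\Lambda(\theta(t))=L(x_j)-L(x)-\int\bigl(\theta(t_j)-\theta(t)\bigr)\wedge db_j
\]
by \(t_j-t\), and take the limit.
\end{proof}

\section{Following the critical value to infinity}\label{sec:transport}

Normalize the critical value:
\[
u(r,a)=-\frac{\Lambda(r,a)}{r}+C_1a .
\]
This function is locally Lipschitz, by lemma~\ref{lem:Lip}.
By \eqref{eq:value}, every element of \(\Sol(r,a)\) satisfies
\begin{equation}\label{eq:u}
u(r,a)=\int\eta_a\wedge db-\frac{\cs(b)}{2r}+C_1a .
\end{equation}
Along a smooth path, lemma~\ref{lem:derivative} and \eqref{eq:value} give
\begin{equation}\label{eq:du}
\frac{du}{dt}=r'\,\frac{\cs(b)}{2r^2}+a'\left(\int\dot\eta_a\wedge db+C_1\right)
\end{equation}
at each point of differentiability, for some element of \(\Sol(r,a)\).
The terms in \(\int\eta_a\wedge db\) have cancelled.

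\begin{proposition}\label{prop:transport}
There is a constant \(C_2\), independent of \(R\), so that the following hold with \(\delta=C_2R^{-1/128}\).
\begin{enumerate}
\item
For each \(r\ge R\), the function \(u(r,\cdot)\) is increasing.
Wherever it is differentiable, some element of \(\Sol(r,a)\) has \(N\le C_1\partial_au(r,a)\).
\item
\(\partial_au(R,a)\ge R^{125/128}/C\) for almost every \(a\).
\item
If \(a\pm\delta\in I\), then for all \(r\ge R\),
\[
u(R,a-\delta)\le u(r,a)\le u(R,a+\delta).
\]
\end{enumerate}
\end{proposition}
\begin{proof}
For (1), use a path with \(r\) constant in \eqref{eq:du}, and apply lemma~\ref{lem:N}.
Then (2) follows from lemma~\ref{lem:S}.

For (3), use paths parameterized by \(r\), with
\[
\frac{da}{dr}=\pm Kr^{-129/128}.
\]
The first term of \eqref{eq:du} has absolute value at most \(CNr^{-129/128}\), by lemma~\ref{lem:S}.
The second has sign \(\pm\) and absolute value at least \(KNr^{-129/128}/C_1\).
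Both terms are evaluated on the same solution.
So for a large enough constant \(K\), the function \(u\) is nondecreasing along the paths with the plus sign, and nonincreasing along those with the minus sign.

On \(r\ge R\), each path moves \(a\) by at most \(128KR^{-1/128}\).
Let \(C_2=128K\).
Follow the two paths through \((r,a)\) back to \(r=R\), and use the monotonicity of \(u(R,\cdot)\).
\end{proof}

\begin{corollary}\label{cor:bounded}
For almost every \(a\) with \(a\pm\delta\in I\), there are \(r_j\to\infty\) and elements of \(\Sol(r_j,a)\) whose numbers \(N_j\) are bounded.
\end{corollary}
\begin{proof}
Take any sequence \(r_j\to\infty\).
On the interval in question, the nonnegative functions \(\partial_au(r_j,\cdot)\) have integrals bounded by the total increase of \(u(R,\cdot)\) on \(I\).
By Fatou's lemma, \(\liminf_j\partial_au(r_j,a)<\infty\) for almost every \(a\).
Pass to a subsequence, depending on \(a\), and apply proposition~\ref{prop:transport}(1).
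\end{proof}

\section{Recognizing periodic orbits}\label{sec:limit}

Taubes \cite{Taubes} extracts periodic orbits from solutions with bounded \(N\) by a local analysis of vortices.
For our purposes it is quicker to use a compactness theorem of Parise, Pigati and Stern \cite[theorem 1.2]{PPS}.
Take a Hermitian line bundle on a closed oriented Riemannian 3-manifold, a section \(\sigma\) with \(|\sigma|\le1\), and a unitary connection with curvature \(F\).
Using the real inner product, their \emph{Jacobian} is the 2-form
\[
J=iF+d\langle\nabla\sigma,i\sigma\rangle .
\]
Equivalently,
\[
J(x,y)=2\langle i\nabla_x\sigma,\nabla_y\sigma\rangle+(1-|\sigma|^2)\,iF(x,y).
\]
Their theorem says that if \(\varepsilon_j\to0\) and
\[
\int|\nabla\sigma_j|^2+\varepsilon_j^2|F_j|^2+\frac{(1-|\sigma_j|^2)^2}{4\varepsilon_j^2}
\]
is bounded, then a subsequence of the \(J_j\) converges, as currents, to \(2\pi\Gamma\) for an integral 1-cycle \(\Gamma\).

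\begin{lemma}\label{lem:limit}
There is a constant \(C\) with the following property.
Suppose that \(a\) is aperiodic, and take solutions at \((r_j,a)\) with \(r_j\to\infty\) and \(N_j\to N_\infty<\infty\).
Then \(N_\infty\le C\).
\end{lemma}
\begin{proof}
On the bundle \(E\), let \(\sigma_j=\alpha_j/\max(1,\sup|\alpha_j|)\) and \(\varepsilon_j=r_j^{-1/2}\).
We have \(r_j\int(1-|\psi_j|^2)^2\le CN_j\).
Together with \eqref{eq:curv} and lemma~\ref{lem:basic}, this shows that the energies above are bounded.
Pass to a subsequence for which \(J_j\to2\pi\Gamma\).

We claim that \(\Gamma\) is tangent to \(v\).
The \(E\) component of the Dirac equation gives \(|\nabla_v\alpha_j|\le C(|\nabla\beta_j|+1)\).
Since \(\iota_v\omega_a=0\), equation~\eqref{eq:curv} gives \(|\iota_vF_j|\le|e_j|+C\).
Therefore
\[
|\iota_vJ_j|\le C|\nabla\beta_j||\nabla\alpha_j|+C\bigl(|\nabla\alpha_j|+|e_j|+1\bigr).
\]
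By lemma~\ref{lem:basic}, the first term tends to zero in \(L^1\), and the second is bounded in \(L^2\).
Regard \(\Gamma\) as a 2-form with measure coefficients.
Then \(\iota_v\Gamma\) is absolutely continuous with respect to volume.
But it is carried by a rectifiable set of dimension one, so it vanishes, which proves the claim.

An integral 1-cycle is a sum of simple closed Lipschitz curves, without cancellation of mass \cite[4.2.25]{Federer}.
Each of these curves is tangent to \(v\) almost everywhere.
In a flow box, its transverse coordinates are therefore locally constant, so the curve is a closed orbit of \(v\).
Since \(a\) is aperiodic, \(\Gamma=0\).

Now test \(J_j\to0\) against \(\dot\eta_a\), and recall that \(iF_j=db_j+f_a\):
\[
\int\dot\eta_a\wedge db_j
=\int\dot\eta_a\wedge(J_j-f_a)-\int d\dot\eta_a\wedge\langle\nabla\sigma_j,i\sigma_j\rangle
\le o(1)+C+CN_j^{1/2}.
\]
By lemma~\ref{lem:N}, \(N_\infty\le C+CN_\infty^{1/2}\), so \(N_\infty\le C\).
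\end{proof}

\section{Almost existence}\label{sec:main}

\begin{proposition}\label{prop:null}
In any exact family, the aperiodic values have Lebesgue measure zero.
\end{proposition}
\begin{proof}
As in section~\ref{sec:families}, assume that \(h\neq0\) on \(I\).
Take a large \(R\) as above.
Let \(A_R\) be the set of aperiodic values \(a\), with \(a\pm\delta\in I\), at which the conclusion of corollary~\ref{cor:bounded} holds.

For \(a\in A_R\), lemma~\ref{lem:limit} gives elements of \(\Sol(r_j,a)\) with \(r_j\to\infty\) and \(N_j\le C\).
Equation~\eqref{eq:u} and lemma~\ref{lem:N} then give \(|u(r_j,a)|\le C_3\), for a constant \(C_3\) independent of \(R\).
By proposition~\ref{prop:transport}(3),
\[
u(R,a-\delta)\le C_3,\qquad u(R,a+\delta)\ge-C_3 .
\]
If \(a,a'\in A_R\) and \(a'-a>2\delta\), then proposition~\ref{prop:transport}(2) gives
\[
2C_3\ge u(R,a'-\delta)-u(R,a+\delta)\ge\frac{R^{125/128}}{C}\,(a'-a-2\delta).
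\]
So \(A_R\) has diameter at most \(2\delta+CR^{-125/128}\).

Apart from a null set, every other aperiodic value lies within \(\delta\) of an end of \(I\).
The aperiodic values therefore have outer measure at most
\[
4C_2R^{-1/128}+CR^{-125/128}.
\]
This holds for arbitrarily large \(R\).
\end{proof}

Translating back to Hamiltonians, as in section~\ref{sec:families}, gives our main result.

\begin{theorem}\label{thm:main}
Let \(H\) be a smooth function on a symplectic 4-manifold \((X,\Omega)\).
Let \(I\) be a compact interval of regular values with \(H^{-1}(I)\) compact, and suppose that \(\Omega\) is exact on \(H^{-1}(a)\) for some \(a\in I\).
Then for almost every \(a\in I\), each component of \(H^{-1}(a)\) carries a periodic orbit of the Hamiltonian flow.
\end{theorem}

\begin{corollary}\label{cor:exact}
A smooth proper Hamiltonian on an exact symplectic 4-manifold has a nonconstant periodic orbit on almost every nonempty level.
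In particular, this holds on the cotangent bundle of every surface.
\end{corollary}
\begin{proof}
By properness and Sard's theorem, the regular values form an open set of full measure.
Cover it by countably many compact intervals of regular values.
\end{proof}

\begin{corollary}
The same conclusion holds on every symplectic 4-manifold \(X\) for which the intersection form on \(H_2(X;\mathbb{R})\) is definite or \(H_2(X;\mathbb{R})=0\).
Examples are the fake projective planes, and the cotangent bundle of any closed surface other than the torus, with any magnetic term added to its symplectic form.
\end{corollary}
\begin{proof}
A 2-cycle in a compact regular level can be pushed into a nearby level, so its self-intersection in \(X\) is zero.
Hence it vanishes in \(H_2(X;\mathbb{R})\), and \(\Omega\) is exact on the level.
The zero section over a closed orientable surface has self-intersection equal, up to sign, to the Euler characteristic.
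Over a nonorientable surface, there is no real homology in degree two.
\end{proof}

\begin{corollary}
Let \(\mu\) be a volume form on a closed 3-manifold, and let \(w\) be a nowhere zero smooth vector field with \(\iota_w\mu\) exact.
Then \(w\) is a \(C^\infty\) limit of vector fields of the same kind which have periodic orbits.
\end{corollary}
\begin{proof}
Write \(\iota_w\mu=d\eta\), and take a 1-form \(\zeta\) with \(\zeta(w)>0\).
For small \(a\), the forms \(\eta+a\zeta\) are an exact family on each component.
Apply proposition~\ref{prop:null}.
\end{proof}

\section{Further remarks}

Neither qualification in theorem~\ref{thm:main} can simply be dropped.
Zehnder's torus \cite{Zehnder} shows that some hypothesis on the cohomology class of \(\Omega\) on the level is needed.
The horocycle flow of a closed hyperbolic surface is a level of a magnetic flow \cite{Ginzburg}.
That level is exact, but has no periodic orbit.

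The proof gives no bound on periods that is uniform over all Hamiltonians, because the first usable value of \(R\) depends on the family of levels.
So it does not decide whether the disk cotangent bundle of a hyperbolic surface has finite Hofer--Zehnder capacity.
It does show that any failure of finiteness there would not come with a failure of almost existence.

It is natural to ask whether theorem~\ref{thm:main} holds when the class of \(\Omega\) on the level is a nonzero rational class.
The functional is then no longer gauge invariant, and the bound on \(\cs\) in lemma~\ref{lem:N} would need a substitute.
I have not proved that extension.

\begin{thebibliography}{99}

\bibitem{Problems}
B.~Albach, J.-F.~Barraud, M.~Bialy, J.~Bimmermann et al., \emph{Open problems in billiards and quantitative symplectic geometry}, arXiv:2602.12896, 2026.

\bibitem{AFO}
P.~Albers, U.~Frauenfelder and A.~Oancea, \emph{Local systems on the free loop space and finiteness of the Hofer--Zehnder capacity}, Math. Ann. \textbf{367} (2017).

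\bibitem{Federer}
H.~Federer, \emph{Geometric measure theory}, Springer-Verlag, 1969.

\bibitem{FM}
P.~M.~N.~Feehan and M.~Maridakis, \emph{{\L}ojasiewicz--Simon gradient inequalities for analytic and Morse--Bott functions on Banach spaces}, J. Reine Angew. Math. \textbf{765} (2020).

\bibitem{FP}
U.~Frauenfelder and A.~Pajitnov, \emph{Finiteness of \(\pi_1\)-sensitive Hofer--Zehnder capacity and equivariant loop space homology}, J. Fixed Point Theory Appl. \textbf{19} (2017).

\bibitem{Ginzburg}
V.~L.~Ginzburg, \emph{On the existence and non-existence of closed trajectories for some Hamiltonian flows}, Math. Z. \textbf{223} (1996).

\bibitem{HV}
H.~Hofer and C.~Viterbo, \emph{The Weinstein conjecture in cotangent bundles and related results}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{15} (1988).

\bibitem{HZ87}
H.~Hofer and E.~Zehnder, \emph{Periodic solutions on hypersurfaces and a result by C.~Viterbo}, Invent. Math. \textbf{90} (1987).

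\bibitem{HZ94}
H.~Hofer and E.~Zehnder, \emph{Symplectic invariants and Hamiltonian dynamics}, Birkh\"auser, 1994.

\bibitem{HT}
M.~Hutchings and C.~H.~Taubes, \emph{The Weinstein conjecture for stable Hamiltonian structures}, Geom. Topol. \textbf{13} (2009).

\bibitem{Irie}
K.~Irie, \emph{Hofer--Zehnder capacity of unit disk cotangent bundles and the loop product}, J. Eur. Math. Soc. \textbf{16} (2014).

\bibitem{KM}
P.~Kronheimer and T.~Mrowka, \emph{Monopoles and three-manifolds}, Cambridge University Press, 2007.

\bibitem{PPS}
D.~Parise, A.~Pigati and D.~Stern, \emph{Convergence of the self-dual \(U(1)\)-Yang--Mills--Higgs energies to the \((n-2)\)-area functional}, Comm. Pure Appl. Math. \textbf{77} (2024).

\bibitem{Prasad}
R.~Prasad, \emph{High-dimensional families of holomorphic curves and three-dimensional energy surfaces}, preprint, 2024.

\bibitem{Simon}
L.~Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. (2) \textbf{118} (1983).

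\bibitem{Struwe}
M.~Struwe, \emph{Existence of periodic solutions of Hamiltonian systems on almost every energy surface}, Bol. Soc. Brasil. Mat. \textbf{20} (1990).

\bibitem{Taubes}
C.~H.~Taubes, \emph{The Seiberg--Witten equations and the Weinstein conjecture}, Geom. Topol. \textbf{11} (2007).

\bibitem{TaubesFlow}
C.~H.~Taubes, \emph{Asymptotic spectral flow for Dirac operators}, Comm. Anal. Geom. \textbf{15} (2007).

\bibitem{TaubesErgodic}
C.~H.~Taubes, \emph{An observation concerning uniquely ergodic vector fields in 3-manifolds}, J. G\"okova Geom. Topol. \textbf{3} (2009).

\bibitem{Zehnder}
E.~Zehnder, \emph{Remarks on periodic solutions on hypersurfaces}, Periodic solutions of Hamiltonian systems and related topics, Reidel, 1987.

\end{thebibliography}
\end{document}
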